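# The bootstrap for time series can be almost as accurate as for independent data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a model-free bootstrap for weakly dependent time series that attains the error rates of Efron's bootstrap for independent data, up to a factor $n^\varepsilon$, at every level of iteration. One level gives coverage error $O(n^{-1+\varepsilon})$ for one-sided intervals and $O(n^{-2+\varepsilon})$ for symmetric intervals. Iteration gives any prescribed polynomial rate. The result covers Whittle estimators of misspecified models fitted to nonlinear processes. We also show that some loss is unavoidable: even under geometric dependence, the distribution of the studentized mean cannot be estimated with error of smaller order than $(\log n)/n$.

## 1. Introduction

Kreiss and Paparoditis [17] gave a bootstrap for Whittle estimators that is consistent for nonlinear processes and misspecified models. Consistency alone does not make a bootstrap better than a normal approximation.

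For independent data much more is true. The bootstrap-$t$ has coverage error $O(n^{-1})$ for one-sided intervals and $O(n^{-2})$ for symmetric ones. Each iteration gains a further factor $n^{-1/2}$ or $n^{-1}$, respectively [11, 12]. Härdle, Horowitz and Kreiss [13] identified the poorer accuracy of time series bootstraps as a central unsolved problem. We close this gap, up to $n^\varepsilon$, without a model for the dependence.

**Previous results.**

* For general weakly dependent processes, Götze and Künsch [10] estimate the law of a studentized statistic by the block bootstrap with error $O_P(n^{-3/4+\varepsilon})$. The standard block bootstrap coverage rates are $n^{-3/4}$ (one-sided) and $n^{-5/4}$ (symmetric) [26, 13]. With unrestricted autocorrelation, Inoue and Shintani [15] come arbitrarily close to $n^{-1}$ for symmetric tests.
* Lee and Lai [19] obtain $n^{-2/3}$ with an unstudentized double block bootstrap. They also record earlier doubts that iterating a block bootstrap helps at all.
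* Better rates have required more structure. This includes infinite-order autoregressions with independent innovations [8], Markov processes ($n^{-3/2+\varepsilon}$ for symmetric intervals [14]) and Markov chains with an atom [2]. It also includes modified statistics whose moment functions are uncorrelated beyond a fixed lag [1].
* In the frequency domain, second-order accuracy is known for certain linear processes [9]. For nonlinear processes, [20, 17] prove consistency.
* Lahiri [18] proves Edgeworth expansions of all orders for studentized statistics, and Jirak and Wu [16] prove sharp normal approximation bounds. Neither gives critical values with the accuracy obtained here.

For studentized statistics the rates compare as follows.

| Method | Distribution | One-sided coverage | Symmetric coverage |
|---|---|---|---|
| Efron, independent data | $n^{-1}$ | $n^{-1}$ | $n^{-2}$ |
| Block bootstrap | $n^{-3/4+\varepsilon}$ | $n^{-3/4}$ | $n^{-5/4}$ |
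| **This paper, one level** | $n^{-1+\varepsilon}$ | $n^{-1+\varepsilon}$ | $n^{-2+\varepsilon}$ |
| **This paper, $k$ levels** | | $n^{-(k+1)/2+\varepsilon}$ | $n^{-(k+1)+\varepsilon}$ |

**The method.** We run the stationary bootstrap [23] with several restart probabilities and extrapolate its quantiles to restart probability zero. We iterate additively, as in [12], using *longer* blocks at the inner levels.

Richardson extrapolation has been used in resampling before [3, 4], in particular for spectral estimates [24]. The new point is that it removes the effect of the joins between blocks from the whole Edgeworth expansion. It does so in the real world and in every nested bootstrap world.

## 2. Setting and results

Let $X=(X_t)_{t\in\mathbb Z}$ be strictly stationary in $\mathbb R^d$, with law $P$. Write $\alpha_Y(h)$ for the strong mixing coefficients of a process $Y$. The symbol $O(L^{-\infty})$ means $O(L^{-q})$ for every $q$.

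**(D)** $X_0$ has moments of all orders. For each integer $L$ there is a stationary process $X^L$ on the same probability space such that
$$|X^L_t|\le L,\qquad \alpha_{X^L}(L)=O(L^{-\infty}),\qquad \sup_t\|X_t-X_t^L\|_q=O(L^{-\infty})\ \text{ for every } q<\infty .$$

Given the moments, (D) holds if the mixing coefficients of $X$ decay faster than every power: truncate $X_t$. It also holds if the physical dependence coefficients decay that fast: condition on nearby innovations and truncate.

A *monomial* $w$ is a product of coordinates of the variables $x_t$. We identify monomials that differ by a time shift, and take the earliest time to be $0$. Let $h(w)$ be the latest time. The *gaps* of $w$ are the differences between its consecutive distinct times.

For a stationary law $Q$ put $M(Q)=(E_Qw)_{1\le\deg w\le2}$. Let $\mathfrak B_q$ be the Banach space with norm $\sup_w(1+h(w))^{-q}|M_w|$.

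Extend a sample $x=(x_1,\dots,x_n)$ periodically, and let $P_x$ be the law of a uniformly random shift of it. Let $w_t$ be $w$ shifted by $t$, with times read modulo $n$. Then
$$\hat\mu_x(w):=E_{P_x}w=n^{-1}\sum_{t=1}^n w_t(x).$$

**(E)** The parameter is $\theta(Q)=H(M(Q),0)$, where $H$ is real and measurable, and the following hold.

* For every $q\ge3$, $H$ is $C^\infty$ near $(M(P),0)$ in $\mathfrak B_q\times\mathbb R$.
* The estimator satisfies $\hat\theta(x)=H(M(P_x),1/n)+O(n^{-\infty})$, uniformly for $M(P_x)$ in a $\mathfrak B_3$-neighbourhood of $M(P)$.
* The long-run variance $\sigma^2$ of $\sum_w\partial_wH(M(P),0)\,w(X_{t+\cdot})$ is positive.

This covers smooth functions of means and of circular autocovariances. Examples are regression coefficients, and spectral means and ratio statistics with smooth weights. Whittle estimators are treated in Corollary 3.

### The procedure

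Fix a level $\gamma\in(0,1)$, a number of iterations $k\ge1$, a small $a>0$ and an integer $J\ge1/a$. Put
$$L=\lceil n^a\rceil,\qquad r_i=L^{5^{k-i}},\qquad p_i=r_i^{-4},\qquad m=2r_0,\qquad b_j=(-1)^{j-1}\binom Jj ,$$
for $0\le i\le k$ and $1\le j\le J$. Note that $\sum_jb_j=1$. Define
$$\hat\psi_t=\sum_{\deg w\le 2,\ h(w)\le L}\partial_wH(M(P_x),0)\{w_t(x)-\hat\mu_x(w)\},\qquad \hat\sigma^2(x)=\frac1n\sum_{t=1}^n\sum_{|j|\le m}\hat\psi_t\hat\psi_{t+j}.$$
Set $\hat\sigma=1$ if this expression is undefined or not positive. The root is
$$T(x,Q)=\sqrt n\,\{\hat\theta(x)-\theta(Q)\}/\hat\sigma(x)^s,$$
with $s=1$ (studentized) or $s=0$ (unstudentized). For one-sided intervals put $\beta=1$ and $\langle y\rangle=y$. For symmetric intervals put $\beta=2$ and $\langle y\rangle=|y|$.

Given $Q$, define $Q^p$ as follows. Cut each bond $(t,t+1)$ independently with probability $p$, and fill the resulting segments with independent stretches from $Q$. A stationary bootstrap sample $X^*$ consists of $n$ consecutive observations from $P_x^p$.

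Let $Z$ be an independent standard normal variable and let $\omega>0$. Start with $c_0=0$. Given $c_{i-1}$, let $u_i(x,p)$ be the unique $u$ for which
$$P_x^p\big(\langle T(X^*,P_x^p)+\sqrt\omega Z\rangle\le c_{i-1}(X^*)+u\big)=\gamma. \tag{1}$$
Then set
$$c_i(x)=c_{i-1}(x)+\sum_{j=1}^Jb_j\,u_i(x,jp_i). \tag{2}$$
Thus $c_1$ is a fixed linear combination of $J$ bootstrap quantiles. The corresponding distribution estimate is
$$\hat F(y)=\sum_{j=1}^Jb_j\,P_x^{jp_1}\big(\langle T(X^*,P_x^{jp_1})+\sqrt\omega Z\rangle\le y\big).$$
In the theorems, $x=(X_1,\dots,X_n)$ and $T=T(x,P)$.

**Theorem 1.** *Let $k\ge1$ and $0<\varepsilon\le1/4$. There is $a_0=a_0(k,\varepsilon)>0$ such that the following holds under (D) and (E), for $a\le a_0$ and $\omega=n^{-1+\varepsilon}$:*
$$P\big(\langle T+\sqrt\omega Z\rangle\le c_k\big)=\gamma+O\big(n^{-\beta(k+s)/2+\varepsilon}\big). \tag{3}$$
*Moreover, with probability $1-O(n^{-k-2})$,*
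$$\sup_y\big|\hat F(y)-P(\langle T+\sqrt\omega Z\rangle\le y)\big|\le Cn^{-(1+\beta s)/2+\varepsilon},\qquad |c_k-y_\infty|\le Cn^{-1/2+\varepsilon}, \tag{4}$$
*where $y_\infty$ is the $\gamma$-quantile of the limit law of $\langle T\rangle$.*

By (4), the intervals are first-order equivalent to the usual ones. No Cramér condition is assumed, so discrete data are allowed. The noise $\sqrt\omega Z$ moves the endpoints by $O_P(n^{-1+\varepsilon/2})$. It can be removed under a smoothness condition.

**(S)** $X_t=F((\eta_{t+j})_{j\in\mathbb Z})$ for independent standard Gaussian vectors $\eta_t$. The variable $X_0$ is smooth in the Malliavin sense, and $\sum_{u_1,\dots,u_j}\|\partial_{u_1}\cdots\partial_{u_j}X_0\|_q<\infty$ for all $j\ge0$ and $q<\infty$. Here each $u_l$ runs over all scalar coordinates of $\eta$.

Examples include linear processes with summable coefficients whose innovations are polynomials in $\eta_t$; Laplace innovations are of this form. Other examples are log-Gaussian stochastic volatility models, and recursions $X_t=g(X_{t-1},\eta_t)$ with bounded derivatives and $\sup|\partial_xg|<1$.

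**Theorem 2.** *Assume also (S). Write $c_k^{(\omega)}$ and $\hat F^{(\omega)}$ for the quantities above, and let $\omega_n=n^{-1+\varepsilon}$. Then (3) and (4) hold with $Z$ deleted and with $c_k,\hat F$ replaced by*
$$\bar c_k=\sum_{l=1}^Jb_l\,c_k^{(l\omega_n)},\qquad \bar F=\sum_{l=1}^Jb_l\,\hat F^{(l\omega_n)}.$$

**Corollary 3 (Whittle estimators).** *Let $X$ be scalar and satisfy (D), with spectral density $f$. Let $f_\vartheta(\lambda)$ be positive, even and $2\pi$-periodic in $\lambda$, and jointly $C^\infty$ for $\vartheta$ near a compact set $\Theta$. Suppose that $\int(\log f_\vartheta+f/f_\vartheta)$ has a unique minimizer $\vartheta_0$ in $\Theta$, that $\vartheta_0$ is interior, and that the Hessian there is nonsingular. With $I_n$ the periodogram, let $\hat\vartheta$ minimize*
$$\frac1n\sum_{j=1}^{n-1}\Big\{\log f_\vartheta(2\pi j/n)+\frac{I_n(2\pi j/n)}{f_\vartheta(2\pi j/n)}\Big\}$$
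*over $\Theta$. Then Theorem 1, and under (S) Theorem 2, apply to every smooth scalar function of $\hat\vartheta$ with positive asymptotic variance. Neither linearity nor $f=f_{\vartheta_0}$ is required.*

The factor $n^\varepsilon$ in the first bound of (4) cannot be removed altogether by any method.

**Theorem 4.** *Let $T$ be the studentized mean, tuned as in Theorem 1. Let $P_0$ be the law of independent $N(0,1)$ variables $\eta_t$, and let $P_1$ be the law of*
$$X_t=\eta_t+\frac1{h\sqrt n}\sum_{1\le i<j\le h}\eta_{t-i}\eta_{t-j},\qquad h=\lfloor\tfrac12\log n\rfloor .$$
*Both satisfy $\|X_t-E(X_t\mid\eta_t,\dots,\eta_{t-l})\|_q\le C_qe^{-l}$, with $C_q$ independent of $n$. For large $n$, every estimator $\hat\pi$ based on $X_1,\dots,X_n$ satisfies*
$$\max_{i=0,1}P_i\Big(|\hat\pi-P_i(T\le0)|\ge\frac{\log n}{25n}\Big)\ge\frac14 .$$
*The same holds with $T+\sqrt{\omega_n}Z$ in place of $T$.*

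These are asymptotic results for exact bootstrap probabilities. We have not optimized the tuning constants or the moment assumptions, and we make no finite-sample claims.

**Plan of the proof.** Sections 3 and 4 carry out the iteration on formal Edgeworth expansions. These are holomorphic functions of the moments, so Cauchy's estimates control both the extrapolation and the iteration. Sections 5 and 6 show that the actual procedure agrees with the formal one.

## 3. Formal processes and extrapolation

**Conventions.** Put
$$\nu=n^{-1/2},\quad K=k+2,\quad N=4K+4,\quad D_i=4(N+1)^i,\quad D=D_{k+1},\quad \tau=m^{-2}.$$
We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\le Cm^{C'}B$. The exponent $C'$ depends **only on $k$ and $\varepsilon$**. The constant $C$ may depend on all fixed quantities, including $a$ and $J$.

Only finitely many exponents $C'$ occur. We choose $a_0$ so small that every such $m^{C'}$ is $O(n^{\varepsilon/16})$, and so that $1/a_0\ge2K$. *Negligible* means $O(n^{-\infty})$. Throughout, $n$ is large.

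We use the following form of Richardson extrapolation. If $g$ is holomorphic and bounded by $A$ on $|p|<\varrho$, and $0<Jp\le\varrho/2$, then
$$\Big|g(0)-\sum_jb_jg(jp)\Big|\le C_JA(p/\varrho)^J. \tag{5}$$
Indeed, the left side is the modulus of a $J$th finite difference, and Cauchy's estimate bounds $g^{(J)}$.

Let $\mathcal I$ be the set of monomials of degree between $1$ and $D$ whose gaps are all at most $m$. Then $\#\mathcal I\prec1$. Give $\mathbb C^{\mathcal I}$ the maximum norm. Write $\mu(Q)=(E_Qw)_{w\in\mathcal I}$ and $\mu=\mu(P)$, so that $|\mu|\le C$.

Say that $z\in\mathbb C^{\mathcal I}$ has *range $r$* if $z(w)=z(w')z(w'')$ whenever $w$ splits into $w'$ and $w''$ at a gap larger than $r$. These vectors form a complex manifold. It is parametrized by the coordinates whose gaps are all at most $r$.

### Replacing $H$ by a polynomial

Let $\mathcal B=\{w:\deg w\le2,\ h(w)\le L\}$. Let $\tilde H(z,u)$ be the Taylor polynomial of $H$ at $(M(P),0)$ in the variables $(z(w))_{w\in\mathcal B}$ and $u$, of degree $\lceil2(K+2)/a\rceil+1$.

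The $\mathfrak B_q$-norm is dominated by the maximum norm. Hence $\tilde H$ and its derivatives, as multilinear forms, are $O(1)$ on bounded sets. Define
$$v(z)=\sum_{w,w'\in\mathcal B}\partial_w\tilde H(z,0)\,\partial_{w'}\tilde H(z,0)\sum_{|j|\le m}\{z(w\,w'_{[j]})-z(w)z(w')\},$$
where $w'_{[j]}$ is $w'$ shifted by $j$. On bounded sets,
$$|v(z)-v(z')|\le Cm|z-z'|. \tag{6}$$
If $z$ and $z'$ both have range $r\ge L$, the terms with $|j|>r+L$ vanish, so $m$ can be replaced by $r$ in (6).

By (E), $\partial_wH(M(P),0)=O(h(w)^{-\infty})$. By (D), the covariance of two monomials separated by a gap $g$ is $O(g^{-\infty})$. Therefore $v(\mu)-\sigma^2$ is negligible.

For $0\le i\le k$ put
$$\Omega_i=\{z\text{ of range }r_i:\ |z-\mu|+|v(z)-\sigma^2|<(k+1-i)L^{-1/2}\}.$$
Let $\Omega_i^+$ be the open $\tau$-neighbourhood of $\Omega_i$ in $\mathbb C^{\mathcal I}$. Both families decrease with $i$. Call a sample $x$ *$i$-good* if $\max_t|x_t|\le L$ and $\hat\mu_x\in\Omega_i^+$.

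Suppose that $M$ has entries $O(L^2)$ and is within $O(L^{-1/2})$ of $M(P)$ on $\mathcal B$. Replacing its entries outside $\mathcal B$ by those of $M(P)$ moves it by $O(L^{2-q})$ in $\mathfrak B_q$, and $q$ is arbitrary. By Taylor's theorem, $H$ and its gradient in the $\mathcal B$-coordinates therefore agree at $M$ with those of $\tilde H$, up to $O(n^{-K-2})$. For the gradient this holds in $\ell^1$-norm. In particular, uniformly over $0$-good samples,
$$\hat\theta(x)=\tilde H(\hat\mu_x,\nu^2)+O(n^{-K-1}),\qquad\hat\sigma^2(x)=v(\hat\mu_x)+O(n^{-K-1}). \tag{7}$$

### The bootstrap as a map on moments

For $p\in\mathbb C$ let $\phi(g)=(1-p)^g1\{g\le r\}$. Define the polynomial map
$$(\Gamma_{p,r}z)(w)=\sum_{A}\ \prod_{g\in A}(1-\phi(g))\prod_{g\notin A}\phi(g)\prod_{w'}z(w').$$
Here $A$ runs over the subsets of the list of gaps of $w$, and $w'$ runs over the pieces obtained by cutting $w$ at $A$. Three facts follow directly from the definition.

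1. $\Gamma_{p,r}z$ has range $r$. For $p\in[0,1]$, the map $\Gamma_{p,r}$ has Lipschitz constant $O(1)$ on bounded sets.
2. If $z$ has range $r'\le r$, then $\Gamma_{p,r}z=\Gamma_{p,r'}z$, because cutting a gap larger than $r'$ changes nothing. Hence $\Gamma_{0,r}z=z$, and $|\Gamma_{p,r}z-z|\le C|p|r'$ for bounded $z$ and $|p|r'\le1$.
3. $\mu(Q^p)=\Gamma_{p,\infty}\mu(Q)$.

**Lemma 5.** *Let $1\le i\le k$. For $1\le j\le J$, the map $\Gamma_{jp_i,r_{i-1}}$ sends $\Omega_i^+$ into $\Omega_{i-1}$. If $g$ is holomorphic on $\Omega_{i-1}$ and $|g|\le A$, then*
$$\mathcal E_ig:=\sum_jb_j\,g\circ\Gamma_{jp_i,r_{i-1}}$$
*is holomorphic and bounded by $CA$ on $\Omega_i^+$. Moreover, $|\mathcal E_ig-g|\le CA/n$ on $\Omega_i$.*

*Proof.* Let $z\in\Omega_i$ and let $p$ be complex with $|p|<r_i^{-3}$. By fact 2, $z'=\Gamma_{p,r_{i-1}}z$ has range $r_i$, and $|z'-z|\le Cr_i^{-2}$. The improved form of (6) gives $|v(z')-v(z)|\le C/r_i\le C/L$. So $z'\in\Omega_{i-1}$, with room to spare.

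Now take $p=jp_i$ and move $z$ by less than $\tau$. By fact 1 and (6), this moves $z'$ by $O(\tau)$ and $v(z')$ by $O(1/m)$. The image still has range $r_{i-1}$. This proves the first claim, and the holomorphy and boundedness of $\mathcal E_ig$ follow.

Finally, for $z\in\Omega_i$ apply (5) to $p\mapsto g(\Gamma_{p,r_{i-1}}z)$ with $\varrho=r_i^{-3}$. The error is at most $CAr_i^{-J}\le CA/n$. ∎

## 4. The formal iteration

### Cumulants

Let $z\in\Omega_0$. Extend $z$ to all monomials of degree at most $D$ by factorizing over gaps larger than $m$, and put $z(1)=1$. This defines a formal expectation for polynomials of degree at most $D$ in $x_1,\dots,x_n$. For $w\in\mathcal I$ put
$$U_w=\nu\sum_{t=1}^n\{w_t-z(w)\}.$$

Restrict $U$ to the coordinates of degree at most $D_i$, where $i\le k$. Its formal cumulant of order $j\le N+1$ is defined by the moment–cumulant formula. Write it as $\nu^{|j-2|}\kappa_j(z)$. The array $\kappa_j(z)$ is a polynomial in the coordinates of $z$ of degree at most $D_{i+1}$. We claim that
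$$\kappa_j(z)\prec1,\qquad \kappa_2(z)[\nabla_z\tilde H(z,0),\nabla_z\tilde H(z,0)]=v(z)+O_\prec(\nu^2). \tag{8}$$

For $j=1$, only the $O(m)$ terms $w_t$ that wrap around from time $n$ to time $1$ contribute. For $j\ge2$, a joint cumulant of $j$ terms vanishes if they split into two groups whose times are more than $m$ apart, because all moments then factorize. So only $O(nm^{j-1})$ tuples of times contribute. This proves the first bound.

For the second statement, consider a time $t$ at distance more than $Cm$ from both ends. Its covariances with all other terms sum exactly to $v(z)$, since $z$ has range $r_0\le m-L$. The remaining $O(m)$ times give the error term.

### Expansions

Let $c$ be holomorphic and $O(1)$ on the $\tau$-ball around $z$. Suppose that it depends only on coordinates of degree at most $D_i$. Treat $\nu$ as a variable, keeping the $\kappa_j$ fixed, and set
$$W^\pm(\nu,U)=\frac{\tilde H(z+\nu U,\nu^2)-\tilde H(z,0)}{\nu\,v(z+\nu U)^{s/2}}\mp\{c(z+\nu U)-c(z)\}.$$
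Write its Taylor polynomial in $\nu$ of degree $N-1$ as $\ell\cdot U+V^\pm(\nu,U)$. Here $\ell=\nabla_z\tilde H(z,0)/v(z)^{s/2}$ and $V^\pm(0,U)=0$. By Cauchy's estimates, $V^\pm$ is a polynomial of degree at most $N$ in $U$, with coefficients $\prec1$.

Let $\mathcal K(\nu,\zeta)=\sum_{j=1}^{N+1}\nu^{|j-2|}\kappa_j[\zeta,\dots,\zeta]/j!$. Define polynomials $\pi_j^\pm$ by the formal identity
$$\Big[e^{\,i\xi V^\pm(\nu,\partial_\zeta)}e^{\mathcal K(\nu,\zeta)}\Big]_{\zeta=i\xi\ell}=e^{-\xi^2\kappa_2[\ell,\ell]/2}\sum_{j<N}\nu^j\pi_j^\pm(i\xi)\pmod{\nu^N}. \tag{9}$$
Then $\pi_0^\pm=1$, and $\pi_j^\pm(0)=0$ for $j\ge1$. For complex $|\omega|<1/L$ put $\sigma_*^2=\kappa_2[\ell,\ell]+\omega$ and
$$g_j^\pm(y)=\pi_j^\pm(-\partial_y)\Phi(y/\sigma_*),\qquad G^\pm(y)=\sum_{j<N}\nu^jg_j^\pm(y).$$
By (8), $\sigma_*\to\sigma_s:=\sigma^{1-s}$ uniformly. Define
$$G(y;z,c)=\begin{cases}G^+(y),&\beta=1,\\ G^+(y)-G^-(-y),&\beta=2.\end{cases}$$
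Put $\Phi_1=\Phi$ and $\Phi_2=2\Phi-1$, so that $\Phi_\beta(y_\infty/\sigma_s)=\gamma$.

**Lemma 6.** *Uniformly for real $y$, and for $y$ in bounded subsets of $\mathbb C$,*
$$G(y;z,c)-\Phi_\beta(y/\sigma_*)\prec\nu^\beta,\qquad G(y;z,c)-G(y;z,c')\prec\nu^\beta\sup|c-c'| .$$
*If $c$ is constant, then $g_j^+(0)=0$ for even $j\ge2$.*

*Proof.* The term $j=0$ does not involve $c$. For $j\ge1$, the coefficients of $\pi_j^\pm$ are polynomials of bounded degree in the Taylor coefficients of $c$ at $z$. These polynomials have $\prec1$ terms, with coefficients $\prec1$. Cauchy's estimates now give both bounds for $\beta=1$.

Next, $W^-(\nu,U)=-W^+(-\nu,-U)$ and $\mathcal K(-\nu,\zeta)=\mathcal K(\nu,-\zeta)$. By (9), $\pi_j^-(i\xi)=(-1)^j\pi_j^+(-i\xi)$. Hence
$$g_j^-(-y)=-(-1)^jg_j^+(y)\qquad(j\ge1).$$
For $\beta=2$ the odd powers of $\nu$ therefore cancel, which gives the factor $\nu^2$. If $c$ is constant then $g_j^-=g_j^+$, and the same identity gives the last claim. ∎

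### The recursion

Fix a small complex disc around $y_\infty$. On it, $G(\cdot;z,c)$ converges uniformly to $\Phi_\beta(\cdot/\sigma_s)$, whose derivative does not vanish.

By Rouché's theorem, $G(y;z,c)=\gamma$ has a unique root $y(z,c)$ in the disc. The root is holomorphic in the parameters, and it is real when they are real. Changing $G$ by at most $A$ on the disc changes the root by $O(A)$.

Define
$$\tilde c_0=y_\infty\sqrt{1+\omega},\qquad e_i(z)=y(z,\tilde c_i)-\tilde c_i(z)\quad(z\in\Omega_i),\qquad\tilde c_i=\tilde c_{i-1}+\mathcal E_ie_{i-1}.$$
By induction and Lemma 5, $\tilde c_i$ is holomorphic and $O(1)$ for $z\in\Omega_i^+$ and $|\omega|<1/L$. Locally it depends only on coordinates of degree at most $D_i$, because $\Gamma_{p,r}$ does not raise degrees. So $\tilde c_i$ and $e_i$ are well defined for all $i\le k$.

**Proposition 7.** $\sup_{\Omega_i}|e_i|\prec\nu^{\beta(i+s)}$ *for* $0\le i\le k$.

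*Proof.* Let $A_i=\sup_{\Omega_i}|e_i|$. Clearly $A_0=O(1)$. If $s=1$, then (8) gives $\sigma_*^2=1+\omega+O_\prec(\nu^2)$, and Lemma 6 gives $A_0\prec\nu^\beta$.

For $i\ge1$ and $z\in\Omega_i$,
$$e_i(z)=\{y(z,\tilde c_i)-y(z,\tilde c_{i-1})\}+\{e_{i-1}(z)-\mathcal E_ie_{i-1}(z)\}.$$
By Lemma 5, $|\tilde c_i-\tilde c_{i-1}|\le CA_{i-1}$ on the $\tau$-ball around $z$. By Lemma 6, the first bracket is therefore $\prec\nu^\beta A_{i-1}$. By Lemma 5, the second is $O(A_{i-1}/n)$. Hence $A_i\prec\nu^\beta A_{i-1}$. ∎

## 5. Validity of the expansions

Call a stationary process $Y$, which may depend on $n$, *$i$-regular with parameter $z$* if $z\in\Omega_i$ is real and the following holds. There is a stationary $Y'$ on the same space, with $|Y_t'|\le L$, such that
$$\alpha_{Y'}(r_i),\qquad|\mu(Y')-z|,\qquad P(|Y_0|>L),\qquad\sup_t\|Y_t-Y_t'\|_q\quad(\text{each } q)$$
are negligible. All bounds below are uniform over families for which these quantities are uniformly negligible. Two cases matter.

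* **The data.** By (D), $X$ is $k$-regular with parameter $z^\circ=\Gamma_{0,L}\mu(X^L)$. Both $z^\circ-\mu$ and $v(z^\circ)-\sigma^2$ are negligible. The process is also $i$-regular for every $i\le k$, with the same parameter.
* **Bootstrap worlds.** If $x$ is $i$-good, then $P_x^{jp_i}$ is $(i-1)$-regular with parameter $\Gamma_{jp_i,r_{i-1}}\hat\mu_x$, uniformly in $x$. Take $Y'=Y$, and use Lemma 5 and fact 3. The probability of no restart in $r_{i-1}$ steps is at most $e^{-p_ir_{i-1}}\le e^{-L}$.

Let $U=\sqrt n(\hat\mu_Y-z)$ and $U'=\sqrt n(\hat\mu_{Y'}-z)$, computed from the observations at times $1,\dots,n$. Their difference is negligible in every $L^q$.

By the covariance inequality for strong mixing, moments of $Y'$ of any fixed degree factorize over gaps larger than $r_i$, up to negligible errors. So the argument for (8) shows that cumulants of $U'$ of any fixed order $j$ are $\prec\nu^{|j-2|}$. They differ negligibly from the formal cumulants wherever those were defined. Consequently, moments of $U$ of fixed order are $\prec1$. Markov's inequality gives
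$$P\big(|U|\le n^{\varepsilon/2},\ \max_{t\le n}|Y_t|\le L\big)=1-O(n^{-K}). \tag{10}$$
On this event the sample is $i$-good.

**Proposition 8.** *Let $Y$ be $i$-regular with parameter $z$. Let $c$ be as in Section 4 and real at real points. Put $W=\ell\cdot U+V^\pm(\nu,U)$. If $n^{-1+\varepsilon}\le\omega<1/L$, then*
$$\sup_y|P(W+\sqrt\omega Z\le y)-G^\pm(y)|=O(n^{-K}).$$
*The same holds for $\omega=0$ if $Y$ satisfies (S) with bounds independent of $n$.*

*Proof.* Put $\rho=\varepsilon/4$ and $\xi_0=n^{1/2-\rho}$, and drop the sign $\pm$. Replacing $Y$ by $Y'$ changes $Ee^{i\xi W}$ negligibly for $|\xi|\le\xi_0$. So we take $Y=Y'$ in Steps 1 and 2.

**Step 1: linear statistics.** This step adapts Tikhomirov's method [25]. Fix an integer $R\ge N+1$, depending only on $k$ and $\varepsilon$. Let $\mathcal K_R(\nu,\zeta)$ be defined like $\mathcal K$, but with the true cumulants of $U$ through order $R$. Let $\zeta=i\xi\ell+\zeta'$, with $\xi$ real, $|\xi|\le\xi_0$ and $|\zeta'|\le1/n$. We claim that
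$$Ee^{\zeta\cdot U}=e^{\mathcal K_R(\nu,\zeta)}+O(n^{1-R\rho/2}),\qquad\operatorname{Re}\mathcal K_R(\nu,\zeta)\le C-\sigma_s^2\xi^2/4. \tag{11}$$

Write $S=\zeta\cdot U=\sum_{t=1}^nS_t$, where $S_t=\nu\sum_w\zeta_w(w_t-z(w))$. For a power series in the coordinates of $Y_1,\dots,Y_n$, let $\|\cdot\|$ be the sum of the moduli of its coefficients, each weighted by $L^{\text{degree}}$. This norm is submultiplicative and dominates the supremum norm. We have $\|S_t\|\prec n^{-\rho}$ and $\sum_t|\operatorname{Re}S_t|\prec\nu$. Hence
$$m\|S_t\|\le n^{-\rho/2},\qquad\sum_t|\operatorname{Re}S_t|\le1 .$$

Fix $t$. Let $S^{(l)}$ be the sum of the $S_u$ with $u$ at circular distance at most $l(D+1)m$ from $t$. For $\lambda\in\mathbb C$ define
$$F_0=S_t,\qquad F_l=(F_{l-1}-EF_{l-1})(1-e^{-\lambda S^{(l)}}).$$
For $|\lambda|\le n^{\rho/2}$ and $l\le R$ we have $\|F_l\|\le C(|\lambda|n^{-\rho/2})^l$. With $f(\lambda)=Ee^{\lambda S}$, there is the identity
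$$E[F_{l-1}e^{\lambda S}]=(EF_{l-1})f(\lambda)+E[F_le^{\lambda S}]+E\big[(F_{l-1}-EF_{l-1})e^{\lambda(S-S^{(l)})}\big]. \tag{12}$$

We show that the last term is negligible when $\lambda\in[0,1]$ or $|\lambda|\le1/(4n)$. Its two factors depend on two arcs of the circle $\mathbb Z/n\mathbb Z$ that are at least $m$ apart. Inside $\{1,\dots,n\}$ these arcs form at most three intervals, again at least $m$ apart.

Expand $F_{l-1}$ into monomials. Do the same for the exponential of the $O(m)$ terms of $\lambda(S-S^{(l)})$ that wrap around. Both expansions have norm $O(1)$. The remaining exponential is a product of functions of the separate intervals, each bounded by $e$. Applying the mixing covariance inequality to each resulting product bounds the last term of (12) by $C\alpha_Y(m)$.

Now iterate (12) for $l=1,\dots,R$ and sum over $t$. For the same $\lambda$,
$$f'(\lambda)=A(\lambda)f(\lambda)+B(\lambda)+O(n^{-\infty}),\qquad A=\sum_t\sum_{l<R}EF_l,\quad B=\sum_tE[F_Re^{\lambda S}].$$
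Both $A$ and $B$ are entire. We have $|A|\le Cn$ on $|\lambda|\le n^{\rho/2}$. The function $B$ vanishes to order $R$ at $0$ and is $O(n^{1-R\rho/2})$ on $[0,1]$.

On $|\lambda|\le1/(4n)$ we have $|f|\ge1/2$. By Cauchy's estimates on this disc, the Taylor coefficients of $A$ and $f'/f$ of order less than $R$ differ negligibly. The Taylor polynomial of $f'/f$ of degree $R-1$ is $\Lambda'$, where $\Lambda(\lambda)=\mathcal K_R(\nu,\lambda\zeta)$. Cauchy's estimates on $|\lambda|\le n^{\rho/2}$ bound the Taylor remainder of $A$. Since $|f|\le e$ on $[0,1]$, we obtain
$$f'=\Lambda'f+O(n^{1-R\rho/2})\quad\text{on }[0,1].$$

The first cumulant of $S$ has bounded real part. The second is $-\xi^2(\sigma_s^2+o(1))+O(1)$. Those of order $j\ge3$ are $\prec\nu^{j-2}(1+|\xi|)^j\prec n^{-\rho}(1+\xi^2)$. Hence $\operatorname{Re}\Lambda'(\lambda)\le C-\lambda\sigma_s^2\xi^2/2$ on $[0,1]$. In particular $|e^{\Lambda(1)-\Lambda(\lambda)}|\le C$. Solving the differential equation with $f(0)=1$ proves (11).

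**Step 2: the polynomial statistic.** Choose an even $R'\ge N$ with $R'\rho\ge K+2$. For $|\xi|\le\xi_0$ we have $E|\xi V|^{R'}\prec n^{-K-2}$. So $e^{i\xi V}$ may be replaced by $\sum_{j<R'}(i\xi V)^j/j!$.

Both $Ee^{\zeta\cdot U}$ and $e^{\mathcal K_R}$ are holomorphic in $\zeta'$. Differentiating (11) at most $NR'$ times therefore costs a factor $O(n^{NR'})$ in the error. For $R$ large enough, $Ee^{i\xi W}=\Psi(\nu)+O(n^{-K-1})$, where
$$\Psi(\nu)=\Big[\sum_{j<R'}\frac{(i\xi V(\nu,\partial_\zeta))^j}{j!}\,e^{\mathcal K_R(\nu,\zeta)}\Big]_{\zeta=i\xi\ell}.$$

If $|\xi|\ge L$, then $|\Psi(\nu)|\le n^Ce^{-\sigma_s^2L^2/4}$ by (11). This is negligible, and so is the right side of (9).

If $|\xi|\le L$, regard $\Psi$ as an entire function of $\nu$, with the normalized cumulants fixed. It is $\prec1$ on a disc $|\nu|\le m^{-C'}$. So at $\nu=n^{-1/2}$ it equals its Taylor polynomial of degree $N-1$, up to $O_\prec(\nu^N)$. That polynomial differs negligibly from the right side of (9). In both cases,
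$$Ee^{i\xi W}=e^{-\xi^2\kappa_2[\ell,\ell]/2}\sum_{j<N}\nu^j\pi_j(i\xi)+O(n^{-K-1}),\qquad|\xi|\le\xi_0. \tag{13}$$

**Step 3: inversion.** If $\omega\ge n^{-1+\varepsilon}$, then $e^{-\omega\xi^2/2}$ is negligible for $|\xi|\ge\xi_0$. By (13), the characteristic function of $W+\sqrt\omega Z$ and the Fourier transform of $dG^\pm$ then differ by $O(n^{-K-1})$ for all $\xi$. They also differ by $O_\prec(|\xi|)$, since first absolute moments are $\prec1$.

The derivative of $G^\pm$ is bounded. Apply Esseen's smoothing inequality on $|\xi|\le n^K$, using the second bound for $|\xi|\le n^{-K-1}$. This proves the first assertion.

**Step 4: the case $\omega=0$.** By Step 3, it suffices to prove $Ee^{i\xi W}=O(n^{-K-1})$ for $|\xi|\ge\xi_0$.

Let $\nabla$ now denote the Malliavin derivative, and $\operatorname{div}$ its adjoint. We use two standard facts [22, 21]. First, $\operatorname{div}$ is bounded from the Gaussian Sobolev space $\mathbb D^{j,q}$ to $\mathbb D^{j-1,q}$ for $1<q<\infty$. Second, $\|F-EF\|_q\le C_q\|\nabla F\|_q$ for even $q$, with $C_2=1$.

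Fix $j\ge1$, $q\ge2$ and $w$, and put
$$A(u_1)=\sum_{t=1}^n\sum_{u_2,\dots,u_j}\|\partial_{u_1}\cdots\partial_{u_j}w_t\|_q .$$
Condition (S), Leibniz's rule and Hölder's inequality give $\sum_{u_1}A(u_1)\le Cn$. By stationarity, the terms that do not wrap around contribute $O(1)$ to each $A(u_1)$. The others contribute $O(m)$. Hence
$$\|\nabla^jU_w\|_q^2\le\nu^2\sum_uA(u)^2\prec1 .$$
The operator norm of a symmetric matrix is at most its largest absolute row sum. Taking $j=2$ therefore also gives
$$E\|\nabla^2U_w\|_{\rm op}^q\le\nu^q\sum_uA(u)^q\prec n^{1-q/2}.$$
Thus every fixed Sobolev norm of $W$ is $\prec1$, and $\|\nabla V\|_q\prec\nu$.

Let $\Xi=|\nabla(\ell\cdot U)|^2$. The Poincaré inequality gives $E\Xi\ge\operatorname{Var}(\ell\cdot U)=\sigma_s^2+o(1)$. Applying it to $\Xi$ itself, as in [7], gives $\|\Xi-E\Xi\|_q\prec n^{-1/2+1/(2q)}$. Take $q=2K+6$. Then $\Sigma=|\nabla W|^2$ exceeds $\sigma_s^2/2$ with probability $1-O(n^{-K-1})$.

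Let $\chi$ be a smooth cutoff that equals $0$ below $\sigma_s^2/4$ and $1$ above $\sigma_s^2/2$. Let $g$ be smooth and bounded, with bounded derivatives, and with $g(y)=1/y$ for $y\ge\sigma_s^2/8$. If a smooth variable $F$ vanishes on $\{\Sigma<\sigma_s^2/4\}$, then
$$i\xi\,E[e^{i\xi W}F]=E\big[e^{i\xi W}\operatorname{div}(Fg(\Sigma)\nabla W)\big].$$
By locality of $\nabla$, the divergence again vanishes on that event. Start from $F=\chi(\Sigma)$ and repeat this $4(K+2)$ times. We get $E[e^{i\xi W}\chi(\Sigma)]\prec|\xi|^{-4(K+2)}\le n^{-K-2}$. Removing $\chi(\Sigma)$ costs $O(n^{-K-1})$. ∎

## 6. Proofs of Theorems 1 and 2

Let $n^{-1+\varepsilon}\le\omega<1/L$. Since $\sum_jb_j=1$, replacing $c_0=0$ by another constant does not change $c_1,\dots,c_k$. So take $c_0=\tilde c_0$. We prove by induction that
$$c_i(x)=\tilde c_i(\hat\mu_x)+O(n^{-K})\quad\text{uniformly over }i\text{-good samples }x. \tag{14}$$

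Assume (14) for $i$. Let $Y$ be $i$-regular, with law $Q$ and parameter $z$. The argument for (7) gives $\theta(Q)=\tilde H(z,0)+O(n^{-K-1})$. On the event in (10), equations (7) and (14) give
$$T(Y,Q)\mp\{c_i(Y)-\tilde c_i(z)\}=W^\pm(\nu,U)+O(n^{-K}),$$
where $W^\pm$ is formed with $c=\tilde c_i$.

On the same event, $W^\pm(\cdot,U)$ is holomorphic and $\prec n^{\varepsilon/2}$ on a disc of radius $\tau n^{-\varepsilon/2}$. Truncating its Taylor series at degree $N-1$ costs $O_\prec(n^{\varepsilon/2-N(1-\varepsilon)/2})=O(n^{-K})$.

Apply Proposition 8, and use that $G^\pm$ have bounded derivatives. This gives
$$Q\big(\langle T(Y,Q)+\sqrt\omega Z\rangle\le c_i(Y)+u\big)=G(\tilde c_i(z)+u;\,z,\tilde c_i)+O(n^{-K}), \tag{15}$$
uniformly for real $\tilde c_i(z)+u$ near $y_\infty$. For $\beta=2$ we have subtracted two one-sided probabilities. This is legitimate because $c_i(Y)+u>0$ on the event in (10). For $i=0$ the threshold is not random, so (15) holds for all thresholds (all nonnegative ones if $\beta=2$).

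The derivative of $G$ is bounded below near $y_\infty$. Hence the value of $u$ that makes the left side of (15) equal to $\gamma$ is $e_i(z)+O(n^{-K})$.

If $i<k$ and $x$ is $(i+1)$-good, apply this to $Q=P_x^{jp_{i+1}}$. It yields
$$u_{i+1}(x,jp_{i+1})=e_i(\Gamma_{jp_{i+1},r_i}\hat\mu_x)+O(n^{-K}).$$
Summing with the weights $b_j$ proves (14) for $i+1$.

**Coverage.** Apply (15) to $Y=X$ with $i=k$ and $u=0$. The coverage probability is
$$G(\tilde c_k(z^\circ);z^\circ,\tilde c_k)+O(n^{-K})=\gamma+O(|e_k(z^\circ)|+n^{-K}).$$
Proposition 7 gives (3).

**The bounds (4).** Work on the event in (10) for $Y=X$. There $|\hat\mu_x-z^\circ|\le n^{-1/2+\varepsilon/2}$.

Fix a real $y$. If $\beta=2$ we may assume $y\ge0$. Put
$$g(z)=G(y;z,\tilde c_0)-\Phi_\beta(y/\sqrt{1+\omega}).$$
By (8) and Lemma 6, $g\prec\nu^{\beta s}$ on $\Omega_0$, uniformly in $y$. Apply (15) with $i=0$ to $X$ and to each $P_x^{jp_1}$. This gives
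$$\hat F(y)-P(\langle T+\sqrt\omega Z\rangle\le y)=\{\mathcal E_1g(\hat\mu_x)-\mathcal E_1g(z^\circ)\}+\{\mathcal E_1g(z^\circ)-g(z^\circ)\}+O(n^{-K}).$$
By Lemma 5 and Cauchy's estimate, the two brackets are $\prec\nu^{\beta s}n^{-1/2+\varepsilon/2}$ and $\prec\nu^{\beta s}/n$. This proves the first bound.

Since $v(z^\circ)-\sigma^2$ is negligible, Lemma 6 and Proposition 7 give $\tilde c_k(z^\circ)-y_\infty\prec\nu+\omega$. Also $\tilde c_k(\hat\mu_x)-\tilde c_k(z^\circ)\prec n^{-1/2+\varepsilon/2}$. With (14), this proves the second bound and completes Theorem 1.

**Theorem 2.** The functions $\tilde c_k$ and $G(y;z,\tilde c_0)$ are bounded and holomorphic in $|\omega|<1/L$. Apply (5) in the variable $\omega$. The error is $O((L\omega_n)^J)=O(n^{-K})$.

Thus, on $k$-good samples, $\bar c_k$ and $\bar F$ agree up to $O(n^{-K})$ with the formal quantities at $\omega=0$. Under (S), Proposition 8 holds for $X$ with $\omega=0$. So (15) holds for $X$ with $\omega=0$, both for $i=0$ and for $i=k$ with $\bar c_k$ in place of $c_k$. Proposition 7 includes $\omega=0$. The proofs of (3) and (4) now apply unchanged. ∎

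## 7. Proof of Corollary 3

We verify (E). Write $1/f_\vartheta(\lambda)=\sum_h\varphi_h(\vartheta)e^{ih\lambda}$. The coefficients $\varphi_h$ and their $\vartheta$-derivatives are $O(|h|^{-\infty})$, uniformly on $\Theta$. Put $\gamma_M(h)=M_{x_0x_{|h|}}-M_{x_0}^2$ and
$$\mathcal D(\vartheta,M,u)=\frac1{2\pi}\int_{-\pi}^\pi\log f_\vartheta-u\log f_\vartheta(0)+\frac1{2\pi}\sum_h\varphi_h(\vartheta)\gamma_M(h).$$
For every $q$, this function is $C^\infty$ in $\vartheta$ and $(M,u)\in\mathfrak B_q\times\mathbb R$. At $(M(P),0)$ it is the population criterion divided by $2\pi$.

By compactness and uniqueness, its minimizers are close to $\vartheta_0$ when $(M,u)$ is close to $(M(P),0)$. By the implicit function theorem, the minimizer is then unique and $C^\infty$ in $(M,u)$.

For a sample $x$,
$$\gamma_{M(P_x)}(h)=\frac{2\pi}n\sum_{j=1}^{n-1}I_n(2\pi j/n)e^{2\pi ijh/n}.$$
Riemann sums of smooth periodic functions have negligible error. Hence the Whittle criterion differs from $\mathcal D(\cdot,M(P_x),1/n)$ by a deterministic function that is negligible in $C^2(\Theta)$. Since the Hessian is nonsingular, the two minimizers differ negligibly. This is (E). ∎

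The bootstrap parameter $\theta(P_x^p)$ is explicit here. It is obtained from the Whittle fit to the autocovariances $(1-p)^{|h|}\gamma_{M(P_x)}(h)$.

## 8. Proof of Theorem 4

Put $b=1/(h\sqrt n)$ and $q_t=\sum_{1\le i<j\le h}\eta_{t-i}\eta_{t-j}$. By Gaussian hypercontractivity, $\|bq_t\|_q\le C_qn^{-1/2}\le C_qe^{-h}$. The process depends on only $h$ lags, so the stated dependence bound follows.

Define $\mu$, $\sigma^2=1$ and $\Omega_0$ from $P_0$. Then $|\mu(P_1)-\mu|=O(\nu)$. By (6), both laws are $0$-regular, with parameters $\mu(P_0)$ and $\mu(P_1)$. Both satisfy (S) uniformly in $n$.

Use (15) with $i=0$, for $\omega=0$ or $\omega=\omega_n$, together with the last claim of Lemma 6. Under either law,
$$P(T+\sqrt\omega Z\le0)=\tfrac12+\nu g_1^+(0)+O_\prec(\nu^3).$$

We compute $g_1^+(0)$. Let $\kappa=\sum_{i,j}\operatorname{cum}(X_0,X_i,X_j)$. Put $U_1=U_{x_0}$ and $U_2=\sum_{|j|\le m}U_{x_0x_j}$. With $v=v(z)=1+o(1)$,
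$$W^+=v^{-1/2}U_1-\tfrac12\nu v^{-3/2}U_1U_2+\cdots.$$
Both $\kappa_3[U_1,U_1,U_1]$ and $\kappa_2[U_1,U_2]$ equal $\kappa+O_\prec(\nu^2)$. Up to errors $O_\prec(\nu^2)$ in the coefficients, (9) gives
$$\pi_1^+(y)=\kappa v^{-3/2}\{y^3/6-y(1+y^2)/2\}.$$
Therefore
$$g_1^+(0)=\frac{\kappa\,(1+o(1))}{6\sqrt{2\pi}}+O_\prec(\nu^2).$$

Under $P_0$ we have $\kappa=0$. Under $P_1$, the terms linear in $b$ contribute $3bh(h-1)$ to $\kappa$. The quadratic terms vanish by parity, and the cubic terms are nonnegative. So the two probabilities differ by at least
$$(1+o(1))\frac{\log n}{4\sqrt{2\pi}\,n}>\frac{2\log n}{25n}.$$

Under $P_1$, condition on $(\eta_t)_{t\le0}$. The observations then determine the innovations recursively, and $X_t$ given the past is $N(bq_t,1)$. By the chain rule and convexity, the Kullback–Leibler divergence of the sample law under $P_1$ from that under $P_0$ is at most $nb^2Eq_0^2/2\le1/4$. By Pinsker's inequality, their total variation distance is below $1/2$.

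The estimator $\hat\pi$ cannot be within $(\log n)/(25n)$ of both targets. So the two error probabilities sum to at least $1/2$. ∎

## References

The use of small added noise to avoid Cramér's condition is classical; see [5]. Bootstrap iteration was also developed in [6].

1. D. W. K. Andrews (2004). The block–block bootstrap: improved asymptotic refinements. *Econometrica* 72.
2. P. Bertail and S. Clémençon (2006). Regenerative block bootstrap for Markov chains. *Bernoulli* 12.
3. P. Bertail and D. N. Politis (2001). Extrapolation of subsampling distribution estimators: the i.i.d. and strong mixing cases. *Canad. J. Statist.* 29.
4. P. J. Bickel and J. A. Yahav (1988). Richardson extrapolation and the bootstrap. *J. Amer. Statist. Assoc.* 83.
5. S. N. Lahiri (1993). Bootstrapping the studentized sample mean of lattice variables. *J. Multivariate Anal.* 45.
6. R. Beran (1987). Prepivoting to reduce level error of confidence sets. *Biometrika* 74.
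7. S. Chatterjee (2009). Fluctuations of eigenvalues and second order Poincaré inequalities. *Probab. Theory Related Fields* 143.
8. E. Choi and P. Hall (2000). Bootstrap confidence regions computed from autoregressions of arbitrary order. *J. R. Stat. Soc. B* 62.
9. R. Dahlhaus and D. Janas (1996). A frequency domain bootstrap for ratio statistics in time series analysis. *Ann. Statist.* 24.
10. F. Götze and H. R. Künsch (1996). Second-order correctness of the blockwise bootstrap for stationary observations. *Ann. Statist.* 24.
11. P. Hall (1992). *The Bootstrap and Edgeworth Expansion.* Springer.
12. P. Hall and M. A. Martin (1988). On bootstrap resampling and iteration. *Biometrika* 75.
13. W. Härdle, J. Horowitz and J.-P. Kreiss (2003). Bootstrap methods for time series. *Internat. Statist. Rev.* 71.
14. J. L. Horowitz (2003). Bootstrap methods for Markov processes. *Econometrica* 71.
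15. A. Inoue and M. Shintani (2006). Bootstrapping GMM estimators for time series. *J. Econometrics* 133.
16. M. Jirak and W. B. Wu (2026). Uniform and nonuniform Berry–Esseen bounds for Studentized sums and U-statistics under weak dependence. arXiv:2612.09246.
17. J.-P. Kreiss and E. Paparoditis (2021). Bootstrapping Whittle estimators. arXiv:2107.11270.
18. S. N. Lahiri (2010). Edgeworth expansions for studentized statistics under weak dependence. *Ann. Statist.* 38.
19. S. M. S. Lee and P. Y. Lai (2008). Improving coverage accuracy of block bootstrap confidence intervals. arXiv:0804.4361.
20. M. Meyer, E. Paparoditis and J.-P. Kreiss (2020). Extending the validity of frequency domain bootstrap methods to general stationary processes. *Ann. Statist.* 48.
21. I. Nourdin, G. Peccati and G. Reinert (2009). Second order Poincaré inequalities and CLTs on Wiener space. *J. Funct. Anal.* 257.
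22. D. Nualart (2006). *The Malliavin Calculus and Related Topics*, 2nd ed., Chapter 1. Springer.
23. D. N. Politis and J. P. Romano (1994). The stationary bootstrap. *J. Amer. Statist. Assoc.* 89.
24. D. N. Politis and J. P. Romano (1995). Bias-corrected nonparametric spectral estimation. *J. Time Series Anal.* 16.
25. A. N. Tikhomirov (1980). On the convergence rate in the central limit theorem for weakly dependent random variables. *Theory Probab. Appl.* 25.
26. J. Zvingelis (2003). On bootstrap coverage probability with dependent data. In *Computer-Aided Econometrics* (D. Giles, ed.). Dekker.
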